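# Korn meets Riemann via Read and Shockley: Curved Crystals and Branched Grain Boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact Riemannian manifold $M$ of dimension $n\ge2$ we study crystals with lattice spacing $\varepsilon$. These are incompatible tensor fields whose circulations outside a core set are lattice vectors. Their energy $E_\varepsilon$ is the nonlinear elastic energy plus the volume of the cores. If $M$ is not flat, we prove that for small $\varepsilon$
$$c\,\varepsilon\,\mathfrak f(M)\le\inf E_\varepsilon\le C\,\varepsilon\,\mathfrak f(M),\qquad \mathfrak f(M)=\inf_R\int_{J_R}|[R]|\log\Big(3+\frac1{|[R]|}\Big)\,d\mathcal H^{n-1}\in(0,\infty).$$
Here $R$ runs through the orthonormal frames of class $SBV$ with vanishing approximate covariant derivative, and $c,C$ do not depend on $M$. Every sequence of energy $O(\varepsilon)$ subconverges to such a frame.

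Thus curvature is removed at the price of a surface energy. It is removed by grain boundaries, never by a smooth density of dislocations, and these boundaries have infinite area in every curved region. On a disc, $\mathfrak f(M)$ is a branched transport cost of the Gauss curvature. On a unit ball of small curvature $\pm\kappa$, the least energy is comparable to $\min\{\kappa^2,\varepsilon\kappa\log(1/\kappa)\}$.

## 1 Introduction

Neff, Pauly and Witsch [NPW] extended Korn's inequality to tensor fields $T$ which are not gradients. They bound the $L^2$-distance of $T$ from a piecewise constant skew-symmetric field by $\|\operatorname{sym}T\|_{L^2}+\|\operatorname{Curl}T\|_{L^2}$. They also treat media with structural changes, whose stress-free state varies from point to point. Such a medium is a Riemannian manifold. If it is curved, no deformation is free of stress, and the material can remove the stress only by becoming incompatible, that is, by creating dislocations. We determine what this costs and how the dislocations are arranged.

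The main result is Theorem 12: the cost is of exact order $\varepsilon$ on every non-flat $M$. The obvious constructions do not reach this order. Heuristically, evenly spread dislocations cost $\varepsilon|\log\varepsilon|$, and grains of one size $\rho$ with unrelated orientations cost $\rho^4+\varepsilon/\rho\gtrsim\varepsilon^{4/5}$. The order $\varepsilon$ is reached by a hierarchy of grain boundaries with misorientation $\rho^2$ at scale $\rho$. Corollary 13 shows that infinitely fine structure is unavoidable.

The proof combines three tools:

- **(QR)** a rigidity estimate for quantized fields which needs no $\operatorname{Curl}$ term (Theorem 8);
- **(RP)** an interpolation between lattices by random phases (Lemma 10);
- **(BC)** a branching construction for frames (Lemma 11).

### 1.1 Korn's inequality and rigidity for incompatible fields

The nonlinear counterpart of Korn's inequality is due to Friesecke, James and Müller [FJM]. In the plane, versions with $\operatorname{Curl}T$ a measure were proved in [GLP] and [MSZ]. Conti and Garroni [CG] obtained the sharp linear and nonlinear versions in all dimensions, which [NPW] had asked for. These estimates pay for incompatibility by its total mass. They therefore do not distinguish a grain boundary from a diffuse cloud of dislocations.

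### 1.2 Quantized dislocations

This distinction comes from the quantization of Burgers vectors. Read and Shockley [RS] predicted the energy $\varepsilon\theta\log(1/\theta)$ per unit area for a grain boundary of small angle $\theta$. Lauteri and Luckhaus [LL] introduced the model used here and proved this law in the Euclidean plane. Fortuna, Garroni and Spadaro [FGS] upgraded it to $\Gamma$-convergence. These two papers are the closest earlier work.

A limit theorem in flat space does not transfer to $M$ by localization, because flattening a ball of fixed radius costs much more than $\varepsilon$. We have to work on balls of radius $\varepsilon^{1/3}$, and so we need an inequality at finite $\varepsilon$. This is (QR). Its proof uses a packing estimate modelled on the one of Cohen, Dahmen, Daubechies and DeVore for $BV$ [CDDD], and a selection of good scales in the spirit of [LL, CGM].

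### 1.3 Curvature

Without dislocations, the elastic energy of a curved body is bounded away from zero [LP]. The classical continuum theory [BBS] describes a relaxed body by a smooth frame, whose torsion is the dislocation density. For its derivation as a limit of isolated dislocations, see [KM]. In [LL] it is asked how this picture relates to a structure of micrograins.

In physics, chains of dislocations called scars were predicted and observed on curved surfaces [BNT, Ba, AG]. We know of no earlier proof of the energy scaling, nor of the link with branched transport. The dyadic scheme in (BC) follows the irrigation patterns of [X, MSM] and is related to Alberti's Lusin theorem [Al]. The averaging in (RP) is a variant of the projection device of [HKL].

Our bounds match up to constants. We do not identify the exact surface energy density, and, as in [LL, FGS], we do not identify orientations related by a lattice symmetry.

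## 2 Definitions and preliminaries

Fix $n\ge2$ and a lattice $\Lambda=A\mathbb Z^n$. We write $a\lesssim b$ if $a\le Cb$ with $C=C(n,\Lambda)$. The function
$$\Theta(z):=z\log(3+1/z)$$
is increasing and concave, hence subadditive, and $\Theta(z)\ge z$.

### 2.1 Crystals and polycrystals

Let $M$ be a compact, connected, oriented, smooth Riemannian $n$-manifold with smooth, possibly empty, boundary. We regard it as part of a larger manifold. Tensor fields are $\mathbb R^n$-valued one-forms, and $\mathcal K_x$ is the set of orientation preserving isometries $T_xM\to\mathbb R^n$. For a field $R\in SBV$ we write $\nabla R$ for the approximate covariant derivative, $J_R$ for the jump set and $[R]$ for the jump. We put
$$\mathcal F(R):=\int_{J_R}\Theta(|[R]|)\,d\mathcal H^{n-1}.$$

**Definition 1.**

(i) An *$\varepsilon$-crystal* is a pair $(\beta,S)$, with $S$ closed and $\beta\in L^2$, such that $\beta=du$ on $M\setminus S$ for some $u\in H^1_{\rm loc}(M\setminus S;\mathbb R^n/\varepsilon\Lambda)$. With $S_\varepsilon$ the $\varepsilon$-neighbourhood of $S$, its energy is
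$$E_\varepsilon(\beta,S):=\int_M\operatorname{dist}^2(\beta,\mathcal K)+\operatorname{vol}(S_\varepsilon).$$

(ii) A *polycrystal* is a field $R\in SBV(M)$ with $R\in\mathcal K$ and $\nabla R=0$ almost everywhere. We put $\mathfrak f(M):=\inf\mathcal F(R)$, taken over all polycrystals.

We use Ambrosio's theorem [AFP, Theorems 4.7 and 4.8] in the following form.

**(A)** Let $f_k\in SBV$ be uniformly bounded scalar functions, with $\|\nabla f_k\|_{L^2}$ and $\mathcal F(f_k)$ bounded. Then a subsequence converges in $L^1$ to some $f\in SBV$, with $\nabla f_k\rightharpoonup\nabla f$ and $\mathcal F(f)\le\liminf\mathcal F(f_k)$.

Applied to components in local charts, (A) holds for tensor fields with $\mathcal F(f)\lesssim\liminf\mathcal F(f_k)$.

Let $\kappa$ bound the curvature tensor near $M$. Let $\Pi_x(y):T_yM\to T_xM$ be parallel transport along the shortest geodesic. There is $r_0=r_0(M)>0$, with $\kappa r_0^2\le1$, such that the following standard facts hold for $r\le r_0$ on balls about $x\in M$ of radius $\lesssim r$:
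$$|d\exp_x^{-1}-\Pi_x|\lesssim\kappa r^2,\qquad|\nabla\Pi_x|\lesssim\kappa r.\tag{2.1}$$
Loops of length $\lesssim r$ have holonomy within $O(\kappa r^2)$ of the identity. The part of such a ball in $M$ lies in a subset of $M$ which is a ball or half-ball of radius $\lesssim r$ in a 2-bi-Lipschitz chart.

By slicing [AFP, Section 3.11], almost every coordinate segment $\gamma$ from $y$ to $y'$, with parallel transport $\Pi_\gamma$, satisfies
$$|R(y)-R(y')\Pi_\gamma|\le\int_\gamma|\nabla R|+\sum_{\gamma\cap J_R}|[R]|.\tag{2.2}$$
If $\gamma$ has length $\lesssim r$, and $\vartheta\ge0$ is a Borel function, then integration over its translates gives
$$\int\sum_{(y+\gamma)\cap J_R}\vartheta(|[R]|)\,dy\lesssim r\int_{J_R}\vartheta(|[R]|)\,d\mathcal H^{n-1}.\tag{2.3}$$
Only the part of $J_R$ met by the translates is needed on the right.

### 2.2 Tensor fields on cubes

Fix $1<p<q<\frac n{n-1}$, and put $\sigma:=\frac np-n+1\in(0,1)$ and $\gamma_0:=\frac\sigma{2n}$. Fix $s<1$ so close to $1$ that $p<\frac{sn}{n-1}$ and $\frac1s-1<\gamma_0$.

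Let $\Omega=(0,2^{k_*})^n$ and $\beta\in L^2(\Omega;\mathbb R^{n\times n})$. All cubes $Q\subset\Omega$ are dyadic, with side $\ell_Q$, and $Q^*:=3Q\cap\Omega$. A *box of size $\ell$* is a rectangle made of cubes of side $\ell$, at most three in each direction. For such a box put
$$m(U):=\ell^{1-n/p}\inf_v\|\beta-\nabla v\|_{L^p(U)},\qquad m_Q:=m(Q^*).$$
Roughly, $m_Q$ is the net number of dislocations passing near $Q$. It is invariant under the rescaling $\beta\mapsto\ell\beta(\ell\,\cdot)$.

Let $\mathcal K$ be $SO(n)$ or $\mathfrak{so}(n)$. Let $d\ge\operatorname{dist}(\beta,\mathcal K)$, and $E:=\int_\Omega d^2$. With the maximal operator $\mathcal M$ put $D:=(\mathcal Md^p)^{1/p}$, so that $\|D\|_{L^2}^2\lesssim E$. Define
$$e_Q:=\ell_Q\sup_{\lambda\ge3}\Big((\lambda\ell_Q)^{-n}\int_{\lambda Q\cap\Omega}d^p\Big)^{1/p}\lesssim\ell_Q\inf_QD,\qquad X_Q:=m_Q+e_Q .$$
Summing a geometric series at each point gives
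$$\sum_{e_Q\ge t}\ell_Q^{n-2}e_Q\lesssim E/t\qquad(t>0).\tag{2.4}$$

The rigidity estimate and Korn's inequality in $L^p$ [FJM, CDM] state that on a box $\min_{R\in\mathcal K}\|\nabla v-R\|_{L^p}\lesssim\|\operatorname{dist}(\nabla v,\mathcal K)\|_{L^p}$. Hence there are $R_Q\in\mathcal K$ with
$$\ell_Q^{1-n/p}\|\beta-R_Q\|_{L^p(Q^*)}\lesssim X_Q,\qquad|R_Q-R_{Q'}|\lesssim\frac{X_Q+X_{Q'}}{\ell_Q}.\tag{2.5}$$
The second estimate holds if $Q,Q'$ are adjacent of equal size, or parent and child.

The next three lemmas are proved in the appendix. For $t>0$ let $\phi_t(m):=\min\{m,t^{1-s}m^s\}$.

**Lemma 2 (Gluing).** *Let $U$ be a box of size $1$. Let $\mathcal P$ be a finite family of cubes in $U$, of side at most $1$, whose doubles cover $U$. Put $\mu_P:=\ell_P^{n-2}m(3P\cap U)$.*

(i) *$\beta=\nabla v+f+h$ in $U$, with $\|f\|_{L^p}\lesssim\sum\ell_P^\sigma\mu_P$ and $\|h\|_{L^q}\lesssim\sum\mu_P$.*

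(ii) *If $\mathcal P'\subset\mathcal P$ and $\sum_{\mathcal P'}\ell_P^{n-2}\le\delta<1$, then $m(U)\lesssim\sum_{\mathcal P\setminus\mathcal P'}\mu_P+\delta^{\gamma_0}\sum_{\mathcal P'}\mu_P$.*

(iii) *If $\operatorname{Curl}\beta\in L^1(U)$, then $m(U)\lesssim\|\operatorname{Curl}\beta\|_{L^1(U)}$.*

**Lemma 3 (Concave Covering).** *If $\mathcal P$ is a finite partition of a box $U$ of size $\ell$ into cubes of side at most $\ell$, then*
$$\ell^{n-2}\phi_t(m(U))\lesssim\sum_{P\in\mathcal P}\ell_P^{n-2}\phi_t(m(3P\cap U)).$$

**Lemma 4 (Concave Sobolev Inequality).** *Let $J=2^j$, and let $Q'$ run through the cubes of side $\ell_Q/J$ in $Q^*$. If $X_{Q'}=x_{Q'}+y_{Q'}$ with non-negative terms, then*
$$m_Q\lesssim J^{2-n}\sum x_{Q'}+\Big(J^{s+1-n}\sum y_{Q'}^s\Big)^{1/s}.$$

Put $N_k(t):=\sum_{\ell_Q=2^k}\ell_Q^{n-2}\phi_t(m_Q)$. Lemma 3 gives
$$N_k(t)\lesssim N_{k'}(t)\qquad\text{for }k\ge k'.\tag{2.6}$$
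The next lemma bounds, over all scales at once, the cubes in which much incompatibility comes with little strain.

**Lemma 5 (Packing).** *There is $K=K(n)\ge1$ such that for all $t>0$ and all $k$*
$$\sum\big\{\ell_Q^{n-2}\phi_t(m_Q):\ \ell_Q\ge2^k,\ m_Q\ge K\max\{t,e_Q\}\big\}\lesssim N_k(t).$$

**Proof.** Let $w(Q):=\ell_Q^{n-2}\phi_t(m_Q)$. Let $G(Q)\le w(Q)$ be the least value of $\sum w(P)$ over partitions of $Q$ into cubes of side at least $2^k$. The number $J=2^j$ will be fixed below. By (2.6) it suffices to treat cubes with $\ell_Q\ge2^{k+j}$.

For these, let $Q'$ denote cubes of side $\ell_Q/J$, and put $\Delta(Q):=\sum_{Q'\subset Q}G(Q')-G(Q)\ge0$. Telescoping over the generations gives
$$\sum_Q\Delta(Q)\le jN_k(t).$$
By Lemma 3, $w(Q')$ is controlled by the sum of $G$ over $Q'$ and its neighbours of equal size. Hence, with $\tilde Q$ running through the cubes of side $\ell_Q$ in $5Q$,
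$$Y:=\ell_Q^{2-n}\sum_{Q'\subset Q^*}w(Q')\lesssim\ell_Q^{2-n}\sum_{\tilde Q}\big(w(\tilde Q)+\Delta(\tilde Q)\big).$$

Apply Lemma 4 with $y_{Q'}=m_{Q'}$ if $m_{Q'}>t$, and $y_{Q'}=0$ otherwise. Since $e_{Q'}\le C_Je_Q$,
$$m_Q\lesssim Y+C_Je_Q+\big((Jt)^{s-1}Y\big)^{1/s}.$$
Now apply $\phi_t$, and use $\phi_t(Y)\le J^{s-1}Y+C_Jt$. With $b(Q):=\ell_Q^{n-2}(t+\phi_t(e_Q))$ we obtain
$$w(Q)\le C_1J^{s-1}\sum_{\tilde Q}\big(w(\tilde Q)+\Delta(\tilde Q)\big)+C_Jb(Q).$$
Moreover $b(\tilde Q)\le C_2b(Q)$. Here $C_1$ and $C_2\ge1$ do not depend on $J$.

Fix $J$ with $5^nC_1C_2J^{s-1}\le\frac12$. Then $\bar w:=(w-2C_Jb)_+$ satisfies
$$\bar w(Q)\le\tfrac12 5^{-n}\sum_{\tilde Q}\big(\bar w(\tilde Q)+\Delta(\tilde Q)\big).$$
Summation gives $\sum\bar w\le\sum\Delta\lesssim N_k(t)$. Finally, if $K^s\ge8C_J$, then $w\le2\bar w$ on the cubes in the statement. $\square$

## 3 Main results

### 3.1 Extending Korn's inequality and rigidity to quantized fields

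Let $(\beta,S)$ be an $\varepsilon$-crystal in a Euclidean cube $\Omega$ of side at least $\varepsilon$. We rescale by a length in $(\varepsilon/2,\varepsilon]$, which changes the lattice by a bounded factor. So we may assume $\varepsilon=1$ and $\Omega=(0,2^{k_*})^n$. We treat two cases at once:
$$\mathcal K=SO(n),\quad d=\operatorname{dist}(\beta,\mathcal K)+1_{S_1};\qquad\qquad\mathcal K=\mathfrak{so}(n),\quad d=|\operatorname{sym}\beta|+|\operatorname{Curl}\beta|+1_{S_1}.$$
In both cases
$$m_Q\lesssim e_Q\ \text{ if }\ell_Q\le1,\qquad N_0(t)\le\sum_{\ell_Q=1}m_Q\lesssim E.\tag{3.1}$$
Indeed, $m_Q=0$ if $Q^*$ misses $S$. Otherwise $S_1$ fills a fixed fraction of $Q^*$, so $e_Q\gtrsim\ell_Q$. Then $m_Q\lesssim e_Q$ follows from $|\beta|\lesssim d+1$ in the first case, and from Lemma 2 (iii) in the second. For unit cubes this gives $m_Q\lesssim e_Q^2\lesssim\int_QD^2$.

Quantization enters through the following lemma.

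**Lemma 6 (Small Circulations Cancel).** $\quad\sum\{\ell_Q^{n-2}m_Q:\ \ell_Q\ge1,\ m_Q\le K\}\lesssim E$.

**Proof.** Let $J=2^j\le\ell_Q$, and let $Q'$ run through the cubes of side $\ell_Q/J$ in $Q^*$. Put
$$Y:=J^{2-n}\sum m_{Q'},\qquad b_Q:=\ell_Q^{1-n/p}|S_1\cap Q^*|^{1/p},\qquad\gamma_1:=1-p/q.$$
We claim that
$$m_Q\lesssim(J^{-\sigma}+Y^{\gamma_1})Y+b_Q\qquad\text{if }Y\le1.\tag{3.2}$$

Let $\chi:=\min\{1,(2\operatorname{dist}(\cdot,S)-1)_+\}$, and rescale $Q^*$ to size $1$. This preserves the lattice. After rescaling, $\|\nabla\chi\|_{L^p}\lesssim b_Q$, and $S_1$ has measure at most $b_Q^p$. Lemma 2 (i) gives $\beta-\nabla v=f+h$ with $\|f\|_{L^p}\lesssim J^{-\sigma}Y$ and $\|h\|_{L^q}\lesssim Y$.

Off $S$, each row of $A^{-1}(f+h)$ is the gradient of an $\mathbb R/\mathbb Z$-valued function $\vartheta$. The function $z:=\chi e^{2\pi i\vartheta}$ lies in $W^{1,p}$, and $\|\nabla z\|_{L^p}\lesssim Y+b_Q$. After adding a constant to $\vartheta$, the mean of $z$ is real and non-negative. By Poincaré's inequality, $B:=S_1\cup\{\operatorname{Re}z\le0\}$ has measure $\lesssim(Y+b_Q)^p$.

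Take a Lipschitz function $T:\mathbb C\to\mathbb R$ with $T(e^{2\pi ix})=x$ for $|x|\le\frac14$. Then $\nabla(T\circ z)=\nabla\vartheta$ off $B$. Therefore
$$m_Q\lesssim\|f+h\|_{L^p(B)}+b_Q\lesssim J^{-\sigma}Y+(Y+b_Q)^{\gamma_1}Y+b_Q,$$
and Young's inequality gives (3.2).

Choose $J$ large and then $t_0\le1$ small. If all $m_{Q'}\le t_0$, then (3.2) yields
$$\ell_Q^{n-2}m_Q\le\tfrac12 3^{-n}\sum\ell_{Q'}^{n-2}m_{Q'}+C\ell_Q^{n-2}b_Q.$$
After summation over $Q$, the first term on the right is absorbed. Three contributions remain.

- At most $CE$ unit cubes meet $S_1$. So $\sum_{\ell_Q=2^k}\ell_Q^{n-2}b_Q\lesssim2^{-\sigma k}E$, which is summable in $k$.
- The cubes $Q'$ with $\ell_{Q'}\ge1$ and $m_{Q'}>t_0$ satisfy $\sum\ell_{Q'}^{n-2}\lesssim E$. This follows from Lemma 5 with $t=t_0/K$ and $k=0$, from (3.1) and from (2.4). So the cubes $Q$ having such a $Q'$ contribute $\lesssim E$.
- Cubes with $1\le\ell_Q<J$ contribute $\lesssim E$, by Lemma 2 (i) and (3.1). $\square$

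For $\ell_Q\ge1$ put $\tau_Q:=1+\log_2\ell_Q$.

**Lemma 7 (Logarithmic Gain).** $\quad\sum\{\ell_Q^{n-2}\min\{m_Q,\tau_Q\}^2:\ \ell_Q\ge1,\ m_Q\ge Ke_Q\}\lesssim E$.

**Proof.** Call $Q$ *plastic* if $\ell_Q\ge1$ and $m_Q\ge K\max\{1,e_Q\}$. Let $\nu_k$ be the sum of $\ell_Q^{n-2}m_Q$ over the non-plastic cubes of side $2^k$. Lemma 6 and (2.4) give $\sum_{k\ge0}\nu_k\lesssim E$.

Let $t\ge1$. Assign to each plastic cube the largest power of two $t'\le\min\{t,m_Q/K\}$. Then $\phi_t(m_Q)\lesssim\phi_{t'}(m_Q)$, and $Q$ is counted in Lemma 5 at level $t'$. There are $O(\log2t)$ levels, and $N_k(t')\le N_k(t)$. With (2.6), we get for $0\le k'<k\le k_*$
$$(k-k')N_k(t)\lesssim\sum_{k'<j\le k}N_j(t)\lesssim\sum_{k'<j\le k}\nu_j+\log(2t)\,N_{k'}(t).$$
The choice $k'=0$ gives $N_k(t)\lesssim E\log(2t)/(k+1)$. We insert this in the same inequality, with $k=2^i$, $k'=2^{i-1}$ and $t=2^{i+1}$:
$$2^iN_{2^i}(2^{i+1})\lesssim\sum_{2^{i-1}<j\le2^i}\nu_j+i^22^{-i}E.$$
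Hence $\sum_{i\ge0}2^iN_{2^i}(2^{i+1})\lesssim E$.

Now consider the plastic cubes with $2^i\le\log_2\ell_Q<2^{i+1}$, and assign levels $t'$ as above with $t=2^{i+1}$. Then $\min\{m_Q,\tau_Q\}^2\lesssim t'\phi_{t'}(m_Q)$. By Lemma 5, these cubes contribute
$$\lesssim\sum_{t'}t'N_{2^i}(t')\lesssim2^iN_{2^i}(2^{i+1}).$$
Unit cubes are covered by (3.1), and cubes with $m_Q<K$ by Lemma 6. $\square$

**Theorem 8 (Rigidity and Korn's Inequality: Quantized Version).** *Let $(\beta,S)$ be an $\varepsilon$-crystal in a Euclidean cube $\Omega$ of side at least $\varepsilon$.*

(i) *There is a piecewise constant $R:\Omega\to SO(n)$ with*
$$\int_\Omega|\beta-R|^2+\varepsilon\mathcal F(R)\lesssim E_\varepsilon(\beta,S).$$

(ii) *If $\operatorname{Curl}\beta\in L^2$, there is a piecewise constant $R:\Omega\to\mathfrak{so}(n)$ with*
$$\int_\Omega|\beta-R|^2+\varepsilon\mathcal F(R)\lesssim\int_\Omega\big(|\operatorname{sym}\beta|^2+\varepsilon^2|\operatorname{Curl}\beta|^2\big)+|S_\varepsilon|.$$

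**Proof.** *Critical cubes.* Call $Q$ *critical* if $\ell_Q\ge1$ and $X_Q\ge\tau_Q$. Then
$$\sum_{Q\text{ critical}}\ell_Q^{n-2}\tau_Q^2\lesssim E.\tag{3.3}$$
For the cubes with $m_Q\ge Ke_Q$ this is Lemma 7. On the others $\tau_Q/\ell_Q\lesssim D$, and $\tau_Q/\ell_Q$ decays geometrically, so they contribute $\lesssim\int D^2$. By the same decay,
$$H:=\sum_{Q\text{ critical}}\frac{\tau_Q}{\ell_Q}1_Q\qquad\text{satisfies}\qquad\|H\|_{L^2}^2\lesssim E.$$

Let $Q(x)$ be the child, containing $x$, of the smallest critical cube containing $x$. If there is no such cube, let $Q(x)=\Omega$. Put $R(x):=R_{Q(x)}$. This field is constant on cubes of side $\frac12$.

*Jumps.* Consider a face across which $R$ jumps, with $x,y$ on its two sides and $\ell:=\ell_{Q(x)}\le\ell_{Q(y)}$. The face lies in $\partial Q(x)$. Join $Q(x)$ to the cube of side $\ell$ containing $y$, and then through its ancestors to $Q(y)$. No cube in this chain is critical.

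Let $\hat Q$ be the critical parent of $Q(x)$. By (2.5), the jump is $\lesssim\tau_{\hat Q}/\ell_{\hat Q}$ if $\ell\ge1$. If $\ell=\frac12$, it is $\lesssim1+e_{\hat Q}$, where we also use (3.1). Since $\Theta(\tau_Q/\ell_Q)\lesssim\tau_Q^2/\ell_Q$ and $\Theta(z)\lesssim1+z^2$, estimate (3.3) gives $\mathcal F(R)\lesssim E$.

*The $L^2$-estimate.* Let $F:=\beta-R$. For $\ell_Q\ge1$, let $Q_-$ be the union of the critical cubes contained in $Q$. Each cube $P=Q(x)$ with $x\in Q_-$ is non-critical. By (2.5) and (3.1), $\int_P|\beta-R_P|\lesssim|P|\tau_{\hat P}/\ell_{\hat P}$ if $\ell_P\ge1$, and $\int_P|\beta-R_P|\lesssim\int_PD$ if $\ell_P=\frac12$. Summing over $P$ gives
$$\int_{Q_-}|F|\lesssim\int_Q(H+D).$$
If $Q$ is critical, then $Q_-=Q$. Otherwise $R=R_{Q^\sharp}$ on $Q\setminus Q_-$, for one cube $Q^\sharp\supset Q$ which is reached from $Q$ through non-critical cubes. The constant $c:=R_Q-R_{Q^\sharp}$ satisfies $|c|\lesssim\tau_Q/\ell_Q$, and $\tau_Q/\ell_Q\le H$ on $Q_-$. Also $c=0$ if $Q=\Omega$. Thus
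$$\frac1{|Q|}\int_Q|F-c|\lesssim\frac{m_Q}{\ell_Q}+\frac1{|Q|}\int_Q(H+D).$$
On cubes with $\ell_Q<1$ the field $R$ is constant, and the mean oscillation of $F$ is $\lesssim\inf_QD$.

Hence the dyadic sharp function of $F$, and the mean of $F$ over $\Omega$, are pointwise bounded by a multiple of
$$\mathcal M(H+D)+\sup\{1_Q\,m_Q/\ell_Q:\ \ell_Q\ge1,\ Q\text{ not critical}\}.$$
In the supremum, the cubes with $m_Q<Ke_Q$ contribute $\lesssim D$. The others have $m_Q<\tau_Q$, so Lemma 7 bounds $\sum|Q|(m_Q/\ell_Q)^2$ by $CE$. The Fefferman–Stein inequality now gives $\|F\|_{L^2}^2\lesssim E$. $\square$

### 3.2 The energy of a curved crystal

We return to $M$. Put $M_r:=\{x\in M:\operatorname{dist}(x,\partial M)>2\sqrt n\,r\}$.

**Lemma 9 (Rigidity: Curved Version).** *Let $\varepsilon\le r\le r_0$. For every $\varepsilon$-crystal there is $\tilde R\in SBV(M_r)$ with $|\tilde R|\le\sqrt n$ and*
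$$\int_{M_r}\big(|\beta-\tilde R|^2+r^2|\nabla\tilde R|^2\big)+\varepsilon\mathcal F(\tilde R)\lesssim E_\varepsilon(\beta,S)+\kappa^2r^4\operatorname{vol}(M).$$

**Proof.** Take a maximal $r$-separated set $\{x_z\}\subset M_r$. Take a partition of unity $\zeta_z$ on $M_r$, supported in $B(x_z,2r)$, with $|\nabla\zeta_z|\lesssim1/r$. Identify $T_{x_z}M$ with $\mathbb R^n$ by an oriented frame.

The pull-back $\beta_z$ of $\beta$ under $\exp_{x_z}$ is an $\varepsilon$-crystal on $(-2r,2r)^n$. By (2.1),
$$\operatorname{dist}(\beta_z,SO(n))\lesssim\operatorname{dist}(\beta,\mathcal K)+\kappa r^2.$$
The images of these cubes have bounded overlap, and $\operatorname{vol}(S_{2\varepsilon})\lesssim\operatorname{vol}(S_\varepsilon)$ by a covering argument. So the Euclidean energies of the $\beta_z$ add up to at most a multiple of the right-hand side.

Let $R_z$ be given by Theorem 8 (i). Put $\tilde R_z:=(R_z\circ\exp_{x_z}^{-1})\Pi_{x_z}$ and $\tilde R:=\sum\zeta_z\tilde R_z$. Then $|\beta-\tilde R_z|\lesssim|\beta_z-R_z|+\kappa r^2$, and
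$$\nabla\tilde R=\sum_z\nabla\zeta_z\otimes(\tilde R_z-\beta)+O(\kappa r).$$
The jumps are estimated by the subadditivity of $\Theta$. $\square$

**Lemma 10 (From Polycrystals to Crystals).** *Let $R$ be a polycrystal, $\varepsilon\le r\le r_0$ and $\theta_0:=\varepsilon/r+\kappa r^2$. There are an $\varepsilon$-crystal $(\beta,S)$ and a field $\bar R$ with $|\bar R|\lesssim1$ such that*
$$E_\varepsilon(\beta,S)+\int_M|\beta-\bar R|^2\lesssim\varepsilon\mathcal F(R)+\theta_0\Theta(\theta_0)\operatorname{vol}(M),$$
$$\int_M|R-\bar R|\lesssim r\mathcal F(R)+\Theta(\theta_0)\operatorname{vol}(M).$$

**Proof.** *Local lattices.* Take a maximal $r$-separated set $\{x_z\}\subset M$, ordered in any way. Put $B_z:=M\cap B(x_z,4r)$. Let $\mathcal F_z$ be the part of $\mathcal F(R)$ in $B(x_z,Cr)$, so that $\sum\mathcal F_z\lesssim\mathcal F(R)$.

Apply (2.2) and (2.3) in a convex chart, together with the holonomy bound. The mean of $\Theta(|R(y)-R(y')\Pi_{y'}(y)|)$ over $y,y'\in B_z$ is then $\lesssim r^{1-n}\mathcal F_z+\Theta(\kappa r^2)$. Fix a point $y'$ for which the mean over $y$ obeys the same bound. Put $u_z:=R(y')\Pi_{y'}(x_z)\exp_{x_z}^{-1}$. By (2.1),
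$$r^{-n}\int_{B_z}\Theta(|R-du_z|)\lesssim r^{1-n}\mathcal F_z+\Theta(\theta_0),\qquad\operatorname{dist}(du_z,\mathcal K)\lesssim\kappa r^2.\tag{3.4}$$
Define the local misorientation
$$\theta_z:=\theta_0+\max_{z':\ \operatorname{dist}(x_z,x_{z'})\le3r}\ \sup_{B(x_z,2r)}|du_z-du_{z'}|\ \lesssim1.$$
The function $|du_z-du_{z'}|$ is constant up to $O(\kappa r^2)$. Averaging it over $M\cap B(x_z,r)\subset B_z\cap B_{z'}$ and using (3.4) gives
$$r^{n-1}\sum_z\Theta(\theta_z)\lesssim\mathcal F(R)+r^{-1}\Theta(\theta_0)\operatorname{vol}(M).\tag{3.5}$$

*Interpolation.* Let $\chi_z$ be the radial cut-off which equals $1$ on $B(x_z,r)$ and decays linearly to $0$ across the shell
$$\Sigma_z:=\{r\le\operatorname{dist}(\cdot,x_z)\le r+\varepsilon/\theta_z\}.$$
Note that $\varepsilon/\theta_z\le r$. The functions $\zeta_z:=\chi_z\prod_{z'<z}(1-\chi_{z'})$ sum to $1$ on $M$.

Let $z(x)$ be the first index with $\chi_z(x)=1$, and put $\bar R:=du_{z(x)}$. The second assertion follows from (3.4). If $\zeta_z(x)\ne0$ and $z\ne z(x)$, then $x\in\Sigma_z$. Let $\theta(x):=\max\{\theta_z:x\in\Sigma_z\}$, with $\theta(x)=0$ outside the shells.

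Let $a_z$ be independent random variables, uniformly distributed in the unit disc of $\mathbb C$. For $k=1,\dots,n$ put
$$\Phi_{z,k}:=\frac{2\pi}\varepsilon(A^{-1}u_z)_k,\qquad Z_k:=\sum_z\zeta_za_ze^{i\Phi_{z,k}},\qquad S:=\bigcup_{z,k}\{x\in\Sigma_z:|Z_k(x)|\le\theta_z\}.$$
Almost surely no $Z_k$ vanishes off the closed set $S$. There we define $u$, modulo $\varepsilon\Lambda$, by $(A^{-1}u)_k:=\frac\varepsilon{2\pi}\arg Z_k$. Put $\beta:=du$ off $S$ and $\beta:=\bar R$ on $S$. This is an $\varepsilon$-crystal.

*Energy.* At almost every $x$, with $z=z(x)$ frozen, $|\nabla(Z_ke^{-i\Phi_{z,k}})|\lesssim\theta/\varepsilon$. Hence
$$|\beta-\bar R|\lesssim\sum_k\frac\theta{|Z_k|}1_{\{|Z_k|>\theta\}},\qquad\big|\nabla|Z_k|\big|\lesssim\frac\theta\varepsilon.$$
At each point some $\zeta_z$ is $\gtrsim1$, so $\mathbb P(|Z_k(x)|\le t)\lesssim t^2$. Therefore $\mathbb E|\beta-\bar R|^2\lesssim\theta\,\Theta(\theta)$.

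Define $\theta^*$ like $\theta$, with each shell thickened by $C\varepsilon$. If $x\in S_\varepsilon$, the gradient bound gives $|Z_k(x)|\lesssim\theta^*(x)$ for some $k$. So $\mathbb P(x\in S_\varepsilon)\lesssim\theta^*(x)^2$.

The thickened shell has volume $\lesssim r^{n-1}\varepsilon/\theta_z$. Thus
$$\mathbb E\Big[\int_M|\beta-\bar R|^2+\operatorname{vol}(S_\varepsilon)\Big]\lesssim\int_M\theta^*\Theta(\theta^*)\lesssim\varepsilon r^{n-1}\sum_z\Theta(\theta_z).$$
Choose a realization which obeys this bound. Then (3.5) and the second part of (3.4) finish the proof. $\square$

It is not obvious that a curved manifold carries any polycrystal.

**Lemma 11 (Branched Polycrystals).** *There is a polycrystal $R$ on $M$ with $\int_{J_R}|[R]|^\alpha\,d\mathcal H^{n-1}<\infty$ for all $\alpha>\frac12$. In particular $\mathfrak f(M)<\infty$. If $M$ lies in a cube of side $\rho$ of a 2-bi-Lipschitz chart, with curvature bounded by $\kappa$ on that cube, then $\mathfrak f(M)\lesssim\rho^{n-1}\Theta(\kappa\rho^2)$.*

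**Proof.** Consider one such coordinate cube. For a dyadic subcube $Q$ with centre $c_Q$, let $\Pi_Q(y)$ be parallel transport from $y$ to $c_Q$ along the coordinate segment. Let $R^0$ be a frame at the centre of the whole cube, extended by this transport. On each cube $Q$ of generation $k+1$ put
$$R^{k+1}:=R^k(c_Q)\,\Pi_Q.$$
The frames $R^{k+1}$ and $R^k$ differ by the holonomy of a triangle of size $\lesssim2^{-k}\rho$. Hence
$$|R^{k+1}-R^k|\lesssim\kappa\rho^24^{-k},\qquad|\nabla R^k|\lesssim\kappa\rho\,2^{-k}.$$
The difference $R^{k+1}-R^k$ jumps only on faces of total area $\lesssim\rho^{n-1}2^k$. So $R^k$ converges uniformly and in the $BV$-norm to a polycrystal $R$. For every increasing concave $\vartheta$ with $\vartheta(0)=0$,
$$\int_{J_R}\vartheta(|[R]|)\,d\mathcal H^{n-1}\lesssim\rho^{n-1}\sum_k2^k\vartheta(\kappa\rho^24^{-k}).$$
The series converges for $\vartheta(z)=z^\alpha$ with $\frac12<\alpha\le1$; larger $\alpha$ follow because jumps are bounded. For $\vartheta=\Theta$ the series is $\lesssim\Theta(\kappa\rho^2)$.

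In general, cover $M$ by finitely many such cubes and use on each point the frame of the first cube containing it. This adds bounded jumps on a set of finite area. $\square$

We can now prove the main result.

**Theorem 12.** *There are $c,C>0$, depending only on $n$ and $\Lambda$, such that the following holds for every $M$ as $\varepsilon\to0$.*

(i) *If $E_\varepsilon(\beta_\varepsilon,S^\varepsilon)=O(\varepsilon)$, then a subsequence of $\beta_\varepsilon$ converges in $L^2$ to a polycrystal $R$. Along any such subsequence,*
$$c\,\mathcal F(R)\le\liminf\varepsilon^{-1}E_\varepsilon(\beta_\varepsilon,S^\varepsilon).$$

(ii) *Every polycrystal $R$ with $\mathcal F(R)<\infty$ is the $L^2$-limit of $\varepsilon$-crystals with*
$$\limsup\varepsilon^{-1}E_\varepsilon(\beta_\varepsilon,S^\varepsilon)\le C\,\mathcal F(R).$$

(iii) *We have*
$$c\,\mathfrak f(M)\le\liminf\varepsilon^{-1}\inf E_\varepsilon\le\limsup\varepsilon^{-1}\inf E_\varepsilon\le C\,\mathfrak f(M)<\infty.$$
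*Moreover, $\mathfrak f(M)=0$ only if $M$ has a global parallel frame. In particular, $\inf E_\varepsilon$ is of exact order $\varepsilon$ on every non-flat $M$.*

**Proof.** Take $r=\varepsilon^{1/3}$. Then $\kappa^2r^4$ and $\theta_0\Theta(\theta_0)$ are $o(\varepsilon)$, and (ii) follows from Lemma 10.

For (i), Lemma 9 gives bounded fields $\tilde R_\varepsilon$ on $M_r$ with
$$\|\beta_\varepsilon-\tilde R_\varepsilon\|_{L^2}\to0,\qquad\|\nabla\tilde R_\varepsilon\|_{L^2}^2=O(\varepsilon^{1/3}),\qquad\mathcal F(\tilde R_\varepsilon)\lesssim\varepsilon^{-1}E_\varepsilon+o(1).$$
By (A), a subsequence converges locally in the interior of $M$ to a field $R$ with $\nabla R=0$ and $\mathcal F(R)\lesssim\liminf\varepsilon^{-1}E_\varepsilon$. Since $\operatorname{dist}(\beta_\varepsilon,\mathcal K)\to0$ in $L^2(M)$, we have $R\in\mathcal K$ almost everywhere, and $\beta_\varepsilon\to R$ in $L^2(M)$. Since $\Theta(z)\ge z$, the field $R$ belongs to $SBV(M)$.

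The inequalities in (iii) follow from (i), (ii) and Lemma 11. If $\mathfrak f(M)=0$, then (A), applied to a minimizing sequence, gives a polycrystal without jumps. This is a weakly parallel frame, hence a smooth parallel frame. $\square$

### 3.3 Consequences and relations to branched transport

Let $\gamma$ be the boundary of a coordinate square with corner $y$ and holonomy $\operatorname{Hol}_\gamma$. Adding (2.2) over the four sides gives, for almost every translate,
$$|R(y)(\operatorname{Hol}_\gamma-I)|\le\int_\gamma|\nabla R|+\sum_{\gamma\cap J_R}|[R]|.\tag{3.6}$$

**Corollary 13 (Infinitely Fine Structure).** *Let $R$ be a polycrystal, and let $U$ be an open set on which the curvature does not vanish identically. Then*
$$\int_{J_R\cap U}|[R]|^{1/2}\,d\mathcal H^{n-1}=\infty,\qquad\text{and so}\qquad\mathcal H^{n-1}(J_R\cap U)=\infty.$$
*The exponent $\frac12$ is optimal. If $M$ is not flat and $\varepsilon$-crystals converge to a frame of class $W^{1,1}$, or to a frame whose jump set has finite area, then $E_\varepsilon/\varepsilon\to\infty$.*

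**Proof.** Shrink $U$ and choose coordinates in which $\operatorname{Riem}(\partial_1,\partial_2)$ stays away from zero. For small $\rho$, the squares of side $\rho$ in these two directions have $|\operatorname{Hol}_\gamma-I|\ge t:=c_U\rho^2$. By (3.6),
$$\sum_{\gamma\cap J_R}\min\{|[R]|,t\}\ge t.$$
Integrate over the translates in $U$ and use (2.3). This gives, for all small $t$,
$$t^{-1/2}\int_{J_R\cap U}\min\{|[R]|,t\}\,d\mathcal H^{n-1}\ge c_U'>0.$$
If $|[R]|^{1/2}$ were integrable, the left-hand side would tend to zero by dominated convergence. Optimality is Lemma 11. The last claim follows from Theorem 12 (i). $\square$

Thus a smooth distribution of dislocations on a curved body is never the limit of ground states. On surfaces, the limit problem is an irrigation problem in the sense of [X, MSM].

**Corollary 14 (Surfaces).** *Let $M$ be diffeomorphic to a closed disc, with Gauss curvature $K_g$. Then*
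$$\mathfrak f(M)=\inf\int_\Gamma\Theta\big(2\sqrt2\,|\sin(\theta/2)|\big)\,d\mathcal H^1.$$
*The infimum is taken over finite vector measures $T=\theta\,\mathbf t\,\mathcal H^1|_\Gamma$, with $\Gamma$ countably rectifiable and $\mathbf t$ its unit tangent, such that $\operatorname{div}T=K_g$ in the interior of $M$.*

**Proof.** Fix a smooth frame $F$. The rotated frame $e^{i\varphi}F$ is parallel exactly if $d\varphi=\omega$, where $\omega$ is the connection form and $d\omega=\pm K_g\operatorname{vol}$.

Every $BV$ map into $S^1$ has a $BV$ lifting [DI]. So, by the chain rule, the polycrystals are exactly the frames $e^{i\varphi}F$ with $\varphi\in SBV$ and
$$D\varphi=\omega+\theta\,\nu\,\mathcal H^1|_{J_\varphi},\qquad\theta=[\varphi].$$
On a disc, a measure of this form is a gradient if and only if it is closed. After rotating $\nu$ by a right angle, this condition reads $\operatorname{div}T=K_g$. Finally, $|[R]|=2\sqrt2|\sin(\theta/2)|$. $\square$

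The curvature is therefore carried along a network, with the concave cost $\theta\log(1/\theta)$ for a small flux $\theta$.

Lemmas 9 and 10 hold at finite $\varepsilon$. So they also locate the transition from elastic to plastic behaviour.

**Theorem 15 (Caps and Saddles).** *Let $M$ be a geodesic ball of radius $1$ in the space of constant curvature $\pm\kappa$, with $0<\kappa\le1/n$. For $\varepsilon\le\varepsilon_0(n,\Lambda)$,*
$$\min\{\kappa^2,\varepsilon\Theta(\kappa)\}\lesssim\inf E_\varepsilon\lesssim\min\{\kappa^2,\varepsilon\Theta(\kappa)\}.$$

**Proof.** Here $r_0$ depends only on $n$.

*Upper bound.* Normal coordinates, with $S=\emptyset$, give $\inf E_\varepsilon\lesssim\kappa^2$. This suffices if $\kappa\le\varepsilon/r_0^3$. Otherwise take $r=(\varepsilon/\kappa)^{1/3}\in[\varepsilon,r_0]$. Then
$$\theta_0\Theta(\theta_0)\lesssim\varepsilon\kappa r\log\big(3+1/(\kappa r^2)\big)\lesssim\varepsilon\Theta(\kappa).$$
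Lemma 11 gives $\mathfrak f(M)\lesssim\Theta(\kappa)$, and Lemma 10 completes the bound.

*Lower bound.* Let $T:=\min\{\kappa^2,\varepsilon\Theta(\kappa)\}$, and suppose that $E_\varepsilon(\beta,S)\le\delta T$ with $\delta$ small. Define $r$ by $\kappa^2r^4=\delta T$. Then $r\le\delta^{1/4}$, and $r\ge\varepsilon$ if $\varepsilon^3\le\delta$. Lemma 9 gives
$$\|\nabla\tilde R\|_{L^2}\lesssim\delta^{1/4}\kappa,\qquad\mathcal F(\tilde R)\lesssim\delta\,\Theta(\kappa),\qquad\|\operatorname{dist}(\tilde R,\mathcal K)\|_{L^2}^2\lesssim\delta.$$
Coordinate squares of a fixed small side near the centre have $|\operatorname{Hol}_\gamma-I|\gtrsim\kappa$. By (2.3) and Chebyshev's inequality, one translate satisfies (3.6) for $\tilde R$ together with
$$\operatorname{dist}(\tilde R(y),\mathcal K)\lesssim\delta^{1/2},\qquad\int_\gamma|\nabla\tilde R|\lesssim\delta^{1/4}\kappa,\qquad\sum_{\gamma\cap J_{\tilde R}}\Theta(|[\tilde R]|)\lesssim\delta\,\Theta(\kappa).$$
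By subadditivity and concavity, the last bound implies $\sum|[\tilde R]|\lesssim\delta\kappa$. So (3.6) gives $\kappa\lesssim\delta^{1/4}\kappa$, which is false for small $\delta=\delta(n,\Lambda)$. $\square$

### 3.4 Conjectures

We expect that $E_\varepsilon/\varepsilon$ $\Gamma$-converges to a functional $\int_{J_R}\Phi(R^+,R^-,\nu)\,d\mathcal H^{n-1}$ on polycrystals, where $\Phi$ is the Euclidean grain boundary energy, known for $n=2$ from [FGS]. Theorem 12 determines the domain of this functional and its size up to constants.

We also expect the theorem to persist when orientations are identified under the point group of $\Lambda$. For the triangular lattice, the cost in Corollary 14 would then have period $\pi/3$, so that branches may end in disclinations. Neither statement is proved here.

## A Appendix

### A.1 Proof of Lemma 2

*A Hodge estimate.* Let $k\in L^p(U)$ be a one-form with $\alpha:=dk\in L^1(U)$. Reflect it across the faces of $U$ to a form on a torus; this creates no surface term in $\alpha$. By Fourier series,
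$$k=dv+\text{const}+\Gamma*\alpha,\qquad|\Gamma(x)|\lesssim|x|^{1-n},\qquad|\nabla\Gamma(x)|\lesssim|x|^{-n}.$$
Hence $\|\Gamma*\alpha\|_{L^q}\lesssim\|\alpha\|_{L^1}$, which proves (iii). For a mollifier $\eta_\varrho$ we have $\|\Gamma-\Gamma*\eta_\varrho\|_{L^p}\lesssim\varrho^\sigma$. So
$$\|\Gamma*\alpha\|_{L^p}\lesssim\varrho^\sigma\|\alpha\|_{L^1}+\|\alpha*\eta_\varrho\|_{L^1}.\tag{A.1}$$

Let $n\ge3$, and let $Z$ be a union of cubes with $\sum\ell^{n-2}\lesssim\delta$. Let $F$ be the projection of $Z$ and its reflections onto the variables $x_3,\dots,x_n$, so that $|F|\lesssim\delta$. In these variables, let $w$ be the gradient of the periodic Newton potential of $1_F$. Then $w$ is continuous,
$$\operatorname{div}w=1_F-O(\delta),\qquad|w|\lesssim\delta^{1/(n-2)}.$$
Since $d\alpha=0$, every smooth $\varphi$ satisfies
$$\int\alpha_{12}\,\varphi\operatorname{div}w=-\sum_{j\ge3}\int w_j\big(\alpha_{12}\partial_j\varphi+\alpha_{2j}\partial_1\varphi+\alpha_{j1}\partial_2\varphi\big).$$
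To justify this, mollify $w$ and pass to the limit. For $|\varphi|\le1$ and $|\nabla\varphi|\lesssim1/\varrho$ it follows that
$$\Big|\int\alpha_{12}\varphi\Big|\lesssim\|\alpha\|_{L^1(U\setminus Z)}+\delta^{1/(n-2)}\varrho^{-1}\|\alpha\|_{L^1}.$$
The same holds for the other components, so by duality this bounds $\|\alpha*\eta_\varrho\|_{L^1}$. With $\varrho=\delta^{1/(2n-4)}$, estimate (A.1) becomes
$$\|\Gamma*\alpha\|_{L^p}\lesssim\|\alpha\|_{L^1(U\setminus Z)}+\delta^{\gamma_0}\|\alpha\|_{L^1}.\tag{A.2}$$

*Gluing.* On $3P\cap U$ write $\beta=\nabla v_P+f_P$, with $\|f_P\|_{L^p}=\ell_P^\sigma\mu_P$. Take cut-offs $\chi_P$ equal to $1$ on $2P$ and supported in $3P$. Order the cubes by decreasing size, and put $\zeta_P:=\chi_P\prod_{P'<P}(1-\chi_{P'})$. Then $\sum\zeta_P=1$ on $U$. Also $|\nabla\zeta_P|\lesssim1/\ell_P$, because the triples of cubes of one size have bounded overlap.

The field $f:=\sum\zeta_Pf_P$ satisfies the bound in (i), and
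$$d(\beta-f)=-\sum d\zeta_P\wedge f_P,\qquad\|d\zeta_P\wedge f_P\|_{L^1}\lesssim\mu_P.$$
The Hodge estimate, applied to the rows of $\beta-f$, gives (i). For (ii), use (A.2) with $Z=\bigcup_{\mathcal P'}3P$, and note that $\ell_P^\sigma\le\delta^{\gamma_0}$ on $\mathcal P'$. If $n=2$, then $\mathcal P'$ is empty. $\square$

### A.2 Proof of Lemma 3

By scaling let $\ell=t=1$. Put $\phi:=\phi_1$ and $\psi(y):=\phi^{-1}(y)=\max\{y,y^{1/s}\}$. Then $\psi(y)/y$ is non-decreasing, and $C\psi(y)\le\psi(Cy)\le C^{1/s}\psi(y)$ for $C\ge1$.

Let $W$ be the sum on the right-hand side. If $W=0$, use Lemma 2 (i). Otherwise we prove $m(U)\le\psi(C_0W)$ by induction on the number of halvings from the size of the box to the smallest side in $\mathcal P$.

For a cube $P$ of side at most $1$ which is a union of members of $\mathcal P$, let $W(P)$ be the part of $W$ coming from these members. Let $\lambda>1$. The *stopping cubes* are the maximal such $P$ with $W(P)>\lambda W\ell_P^{n-2}$. They satisfy $\sum\ell_P^{n-2}\le1/\lambda$, so they have side at most $\frac12$. There are none at the start of the induction.

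Let $\mathcal P_1$ consist of the stopping cubes and the members of $\mathcal P$ outside them. By maximality, every cube $P$ which is a union of members of $\mathcal P_1$ has $W(P)\lesssim\lambda W\ell_P^{n-2}$.

Discard each stopping cube which touches a member of $\mathcal P_1$ at least four times as large. Since $\frac14+\frac1{16}+\dots<\frac12$, the doubles of the retained members still cover $U$.

Let $P$ be a retained stopping cube and $V:=3P\cap U$. Every cube of side $2\ell_P$ meeting $V$ is a union of members of $\mathcal P_1$. So the members of $\mathcal P$ meeting $V$ have side at most $2\ell_P$, and they contribute $\lesssim\lambda W\ell_P^{n-2}$. Split those of side $2\ell_P$ into their children, which changes this bound by a constant. The induction hypothesis then gives
$$m(V)\le\psi(C\lambda C_0W).$$

For the members outside the stopping cubes, $m:=m(3P\cap U)$ satisfies $\phi(m)\le\lambda W$. Hence $m\le\phi(m)\,\psi(\lambda W)/(\lambda W)$. Lemma 2 (ii) with $\delta=1/\lambda$ now yields
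$$m(U)\lesssim\frac{\psi(\lambda W)}\lambda+\frac{\psi(C\lambda C_0W)}{\lambda^{1+\gamma_0}}\lesssim\Big(\frac{\lambda^{1/s-1}}{C_0}+\lambda^{1/s-1-\gamma_0}\Big)\psi(C_0W).$$
Since $1/s-1<\gamma_0$, the induction closes if we choose first $\lambda$ and then $C_0$ large. $\square$

### A.3 Proof of Lemma 4

Rescale to $\ell_Q=1$, and let $W$ be the right-hand side. Let $F$ equal the rescaled $R_{Q'}$ on each $Q'$. By (2.5) and $p<\frac{sn}{n-1}$,
$$\|\beta-F\|_{L^p(Q^*)}\lesssim J^{1-n/p}\Big(\sum x_{Q'}+\big(\sum y_{Q'}^s\big)^{1/s}\Big)\le W.$$
Across a face between $Q'$ and $Q''$, which has area $J^{1-n}$, the field $F$ jumps by $\lesssim J(X_{Q'}+X_{Q''})$.

Let $f$ be an entry of $F$, with median $c$. The Sobolev–Poincaré inequality in $BV$, applied to the truncation of $f-c$ at the levels $\pm z$, gives
$$z\,|\{|f-c|\ge z\}|^{\frac{n-1}n}\lesssim J^{1-n}\sum\min\{z,JX_{Q'}\}\le W+z^{1-s}W^s.$$
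So $|\{|f-c|\ge z\}|\lesssim(W/z)^{sn/(n-1)}$ for $z\ge W$, and hence $\|f-c\|_{L^p}\lesssim W$. Since constant matrices are gradients, $m_Q\lesssim W$. $\square$
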